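\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{THEOREM}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{{\bf Complemented subspaces of Ces\`aro sequence and function spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext[0]{2020 {\it Mathematics Subject Classification}: 46B03, 46B07, 46B42, 46B45, 46E30}
\footnotetext[0]{{\it Key words and phrases}: Ces\`aro spaces, complemented subspaces, unconditional bases, Banach lattices, Gaussian sums, mean ergodic theorem}

\vspace{-12mm}

\begin{abstract}
\noindent {\footnotesize The Ces\`aro sequence space $ces_2$ is shown to have, up to isomorphism, exactly two infinite-dimensional complemented subspaces, $l_2$ and $ces_2$. For every other $1<p<\infty$ the space $ces_p$ has a continuum of pairwise non-isomorphic superreflexive complemented subspaces which are not isomorphic to Banach lattices, and so have no unconditional basis. This alternative also holds for the spaces $(\bigoplus l_1^n)_{l_p}$ and $(\bigoplus l_\infty^n)_{l_p}$ and for the reflexive complemented subspaces of $Ces_p(I)$, where $I=[0,1]$ or $[0,\infty)$.}
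\end{abstract}

\begin{center}
{\bf 1. Introduction and preliminaries}
\end{center}

Much is known about the isomorphic structure of Ces\`aro spaces (see \cite{Be}, \cite{AM09}, \cite{ALM} and the survey \cite{AM14}). Astashkin and Maligranda \cite[Theorem 1]{AM13} placed them in the scale of the real interpolation method:
$$
ces_p=(l_1,l_1(1/k))_{1-1/p,p},\qquad Ces_p[0,\infty)=(L_1,L_1(1/t))_{1-1/p,p},\qquad 1<p<\infty .
$$
Both ends of the first couple are isometric to $l_1$, which is isomorphic to each of its infinite-dimensional complemented subspaces \cite{Pe}. The real method produces a complemented copy of $l_p$ (cf. \cite{Le}). Our subject is the question whether $l_p$ and $ces_p$ are the only infinite-dimensional complemented subspaces of $ces_p$.

Since $ces_p$ is isomorphic to $(\bigoplus l_1^n)_{l_p}$, this is a question about a classical Banach space, and the earlier results point towards a positive answer. Casazza, Kottman and Lin \cite{CKL} proved that this space is primary. Bourgain, Casazza, Lindenstrauss and Tzafriri \cite{BCLT} showed that $c_0$ and the whole space are the only infinite-dimensional complemented subspaces of $(\bigoplus l_1^n)_{c_0}$. Kania and Laustsen \cite{KL} described the operators on $(\bigoplus l_\infty^n)_{l_p}$ through which the identity factors. Their theorem settles the case of complemented subspaces of $ces_p$ whose duals contain $l_\infty^n$ uniformly. As far as we know, the remaining case has not been decided for any $p$.

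The answer depends on $p$. We prove the following two statements.

\begin{itemize}
\item[(A)] {\it Every infinite-dimensional complemented subspace of $ces_2$ is isomorphic to $l_2$ or to $ces_2$.}
\item[(B)] {\it If $1<p<\infty$ and $p\ne2$, then $ces_p$ has a continuum of pairwise non-isomorphic superreflexive complemented subspaces, none of which is isomorphic to a Banach lattice.}
\end{itemize}

The unit vectors form an unconditional basis of $ces_p$. Hence (B) shows, within a classical space, that a complemented subspace need not inherit the existence of an unconditional basis (cf. \cite[Problem 1.d.4]{LT1}). A non-separable complemented subspace of a Banach lattice which is not isomorphic to a lattice was exhibited in \cite{HMST}.

We now fix the notation. Always $1<p<\infty$ and $1/p+1/p'=1$. The {\it Ces\`aro spaces} $ces_p$ and $Ces_p=Ces_p(I)$ are given by the norms
$$
\Big[\sum_{n=1}^\infty\Big(\frac1n\sum_{k=1}^n|x_k|\Big)^p\Big]^{1/p}
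\quad\mbox{and}\quad
\Big[\int_I\Big(\frac1x\int_0^x|f(t)|\,dt\Big)^p dx\Big]^{1/p}.
$$
All Banach spaces are real. The complex spaces which occur in Sections 4--6 are regarded as real ones. We write $X\simeq Y$ for isomorphic spaces and $a\approx b$ for a two-sided estimate. The identity of $X$ {\it $C$-factors} through $Y$ if it equals $VU$ with $U:X\to Y$, $V:Y\to X$ and $\|U\|\,\|V\|\le C$. For an operator $T$, the number $\gamma_p(T)$ is the infimum of $\|U\|\,\|V\|$ over all factorizations $T=VU$ through spaces $L_p(\mu)$. By $c_q(X)$ we denote the infimum of the distortions $\|U\|\,\|U^{-1}\|$ of linear imbeddings of $X$ into spaces $L_q(\mu)$. Recall that Hilbert-valued, and in particular complex, $L_q$-spaces imbed isometrically into real $L_q$-spaces. For a finite sequence of vectors put
$$
G(x_i)=\Big(\E\Big\|\sum_i g_ix_i\Big\|^2\Big)^{1/2},
$$
where the $g_i$ are independent standard Gaussian variables.

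We use the basic properties of ultraproducts \cite{He} and the following results.

\begin{itemize}
\item[(F1)] (Maurey, Pisier; see \cite[Chapters 11, 12 and 14]{DJT}.) If $Y$ does not contain $l_\infty^n$ uniformly, then Gaussian and Rademacher averages are equivalent in $Y$. Moreover, there are $2\le s<\infty$ and $C$ such that every operator $u:C(K)\to Y$ is $s$-summing with $\pi_s(u)\le C\|u\|$.
\item[(F2)] (Sudakov; see \cite[Theorem 3.18]{LeT}.) For every $\eps>0$ there is $N(\eps)$ such that each bounded set $B\subset\mathbb R^m$ is covered by $N(\eps)$ Euclidean balls of radius $\eps\,\E\sup_{v\in B}|\sum g_iv_i|$, whatever $m$ may be.
\item[(F3)] (Kania and Laustsen \cite[Theorem 1.3]{KL}.) If an operator $T$ on $(\bigoplus l_\infty^n)_{l_p}$ is uniformly bounded below on a sequence of subspaces uniformly isomorphic to $l_\infty^n$, $n\in\mathbb N$, then $VTU$ is the identity for some operators $U,V$ on this space.
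\item[(F4)] (Lozanovski\u{\i} \cite{Lo}.) If $X$ is a reflexive Banach function space, then every probability density has the form $xx^*$ with $\|x\|_X\|x^*\|_{X^*}\le2$.
\end{itemize}

The plan is as follows. Section 2 reduces the reflexive complemented subspaces of $Ces_p$ to those of $ces_p$. In Section 3 an approximation lemma for Gaussian sums gives statement (A) (Theorem \ref{T1}). It also shows that a superreflexive lattice complemented in $Ces_p$ is complemented in an $L_p$-space (Theorem \ref{T2}). Sections 4 and 5 prepare the construction, carried out in Section 6, of finite-dimensional spaces which are far from subspaces of $L_q$ although their low-dimensional subspaces are not (Theorem \ref{T3}). Statement (B) is Theorem \ref{T4} in Section 7.

\vspace{3mm}
\begin{center}
{\bf 2. Ces\`aro spaces as $l_p$-sums of $L_1$-spaces}
\end{center}

The first part of the next proposition is known (cf. \cite{GE}, \cite{AM14}). Here $L_1=L_1[0,1]$.

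\begin{proposition}\label{P1}
(i) We have $Ces_p(I)\simeq l_p(L_1)$, and $ces_p\simeq(\bigoplus l_1^{m_n})_{l_p}$ for every unbounded sequence $(m_n)$. In particular, $ces_p\simeq l_p(ces_p)$.

(ii) A reflexive space is isomorphic to a complemented subspace of $Ces_p(I)$ if and only if it is isomorphic to a complemented subspace of $ces_p$.
\end{proposition}

\begin{proof}
(i) On $[0,\infty)$, the monotonicity of $\int_0^x|f|$ and Young's inequality for convolution with a geometric sequence give
$$
\|f\|_{Ces_p}^p\approx\sum_{n\in\mathbb Z}2^{n(1-p)}\Big(\int_0^{2^n}|f|\Big)^p\approx\sum_{n\in\mathbb Z}2^{n(1-p)}\Big(\int_{2^{n-1}}^{2^n}|f|\Big)^p .
$$
Also, $Ces_p[0,1]\simeq Ces_p[0,\infty)$ by \cite{AM09}. The same computation yields $ces_p\simeq(\bigoplus l_1^{2^n})_{l_p}$. Any two sums $(\bigoplus l_1^{m_n})_{l_p}$ with unbounded dimensions are complemented in each other, and the one in which every dimension occurs infinitely often is isometric to its own $l_p$-sum. It remains to use Pe{\l}czy\'nski's decomposition method \cite{Pe}.

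(ii) By (i), $ces_p$ is isomorphic to a complemented subspace of $Ces_p(I)$. Conversely, let $P$ be a projection of $l_p(L_1)$ onto a reflexive subspace $X$. Let $U_n:X\to L_1$ be the $n$th coordinate map and $V_n:L_1\to X$ the restriction of $P$ to the $n$th summand. By reflexivity, $V_nf=\int fh_n$ with $h_n\in L_\infty(X)$, and $U_n$ maps the unit ball onto a uniformly integrable set. The dyadic martingale of $h_n$ converges to $h_n$ boundedly almost everywhere. Hence the conditional expectation $R_n$ with respect to a sufficiently fine dyadic partition satisfies $\|V_n(I-R_n)U_n\|\le2^{-n-1}$. For $R=\bigoplus R_n$ the operator $PR|_X$ is then invertible, and it factors through an $l_p$-sum of finite-dimensional $l_1$-spaces.
\end{proof}

\vspace{3mm}
\begin{center}
{\bf 3. Gaussian sums in $l_p(L_1)$ and complemented subspaces of $ces_2$}
\end{center}

When only Gaussian sums have to be approximated, the number of atoms in the partitions of the last proof can be kept bounded.

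\begin{lemma}\label{L1}
Let $E=l_p(L_1)$. For every $\eps>0$ there is $N$ such that, for all $f_1,\dots,f_m\in E$ and $f_1^*,\dots,f_m^*\in E^*$, some operator $R$ on $E$ satisfies $\gamma_p(R)\le N$ and
$$
\Big|\sum_i\langle f_i-Rf_i,f_i^*\rangle\Big|\le3\eps\,G(f_i)\,G(f_i^*).
$$
\end{lemma}

\begin{proof}
Write $f_i=(f_{in})_n$ and $f_i^*=(f^*_{in})_n$, and put
$$
a_n=\E\Big\|\sum_ig_if_{in}\Big\|_{L_1},\qquad b_n=\E\Big\|\sum_ig_if^*_{in}\Big\|_{L_\infty}.
$$
Then $\|(a_n)\|_p\le G(f_i)$ and $\|(b_n)\|_{p'}\le G(f_i^*)$. Apply (F2) to the essential range of the $\mathbb R^m$-valued function $F_n=(f_{in}^*)_i$. We get a partition of $[0,1]$ into at most $N=N(\eps)$ sets, on each of which the essential oscillation of $F_n$ is at most $2\eps b_n$. If $R_n$ is the corresponding conditional expectation, then $|F_n-R_nF_n|\le2\eps b_n$ a.e., and therefore
$$
\Big|\sum_i\langle f_{in}-R_nf_{in},f^*_{in}\rangle\Big|\le2\eps b_n\int_0^1\Big(\sum_if_{in}^2\Big)^{1/2}=\sqrt{2\pi}\,\eps\,a_nb_n .
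$$
H\"older's inequality gives the required estimate for $R=\bigoplus R_n$. This operator is a contractive projection whose range is $N$-isomorphic to $l_p$.
\end{proof}

\begin{theorem}\label{T1}
Let $X$ be an infinite-dimensional complemented subspace of $ces_2$, or an infinite-dimensional reflexive complemented subspace of $Ces_2(I)$. Then $X\simeq l_2$ or $X\simeq ces_2$.
\end{theorem}

\begin{proof}
By Proposition \ref{P1}, we may regard $X$ as the range of a projection on $(\bigoplus l_1^n)_{l_2}$. If $X^*$ contains $l_\infty^n$ uniformly, then (F3) applies to the adjoint projection. By duality, $X$ contains a complemented copy of $ces_2$, and the decomposition method gives $X\simeq ces_2$.

Suppose that $X^*$ does not contain $l_\infty^n$ uniformly, and regard $X$ as the range of a projection $P$ on $E=l_2(L_1)$. The constants below may depend on $P$. Take $x_1,\dots,x_m\in X$ and put $f=(\sum x_i^2)^{1/2}$. By the Kahane--Khintchine inequalities, $\|f\|_E\approx G(x_i)$. Choose $h\in E^*$ with $\|h\|=1$ and $\langle f,h\rangle=\|f\|_E$, and consider the contraction
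$$
u:L_\infty(\mathbb N\times[0,1])\to X^*,\qquad u\varphi=(\varphi h)|_X .
$$
Let $\varphi_i=x_i/f$ (with $0/0=0$) and $f_i^*=(u\varphi_i)\circ P$. Then $\sum\langle x_i,f_i^*\rangle=\|f\|_E$. By (F1) and Pietsch's domination theorem, $\|u\varphi\|\le C\|\varphi\|_{L_s(\mu)}$ for a probability measure $\mu$ on the spectrum of $L_\infty$. Since $\sum\varphi_i^2\le1$, Fubini's theorem gives $G(f_i^*)\le C$.

Apply Lemma \ref{L1} with a sufficiently small $\eps$, independent of the $x_i$. As $R$ factors through a Hilbert space,
$$
\frac12\|f\|_E\le\sum_i\langle Rx_i,f_i^*\rangle\le G(Rx_i)\,G(f_i^*)\le CN\Big(\sum_i\|x_i\|^2\Big)^{1/2}.
$$
Thus $X$ has type 2. It has cotype 2 as a subspace of $E$, so $X\simeq l_2$ by Kwapie\'n's theorem \cite[Chapter 12]{DJT}.
\end{proof}

For other exponents the lemma leads to a similar conclusion if $X$ has a lattice structure.

\begin{theorem}\label{T2}
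If a superreflexive Banach lattice $X$ is isomorphic to a complemented subspace of $Ces_p(I)$, then it is isomorphic to a complemented subspace of a space $L_p(\mu)$.
\end{theorem}

\begin{proof}
Being separable and reflexive, $X$ can be represented as an order continuous function space on a probability space, with $L_\infty\subset X\subset L_1$ \cite[Theorem 1.b.14]{LT2}. Let $I_X=VU$ be a factorization through $l_p(L_1)$. For every $C$ the set $\mathcal T_C$ of operators $T$ on $X$ with $\gamma_p(T)\le C$ is convex. It is compact in the weak operator topology, because $X$ is reflexive and ultraproducts of $L_p$-spaces are $L_p$-spaces.

Let $w=xx^*$ be a probability density, factorized as in (F4), and let $(A_i)$ be a finite partition. Statement (F1) applies to $X$ and $X^*$, so $G(x\chi_{A_i})\,G(x^*\chi_{A_i})$ is bounded independently of $w$ and $(A_i)$. Use Lemma \ref{L1} for $f_i=U(x\chi_{A_i})$ and $f_i^*=V^*(x^*\chi_{A_i})$. We obtain $T=VRU\in\mathcal T_C$, with $C$ independent of $w$ and $(A_i)$, such that
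$$
\Big\langle\sum_i\chi_{A_i}T\chi_{A_i}x,\,x^*\Big\rangle\ge\frac12 .
$$
The operator $\sum\chi_{A_i}T\chi_{A_i}$ is an average of conjugates of $T$ by changes of signs, and hence belongs to $\mathcal T_C$. A cluster point of these operators, as the partition is refined, commutes with all $\chi_A$. It is therefore the multiplication by some $m\in L_\infty$, and $\int mw\ge1/2$.

The set $\mathcal M$ of all multipliers in $\mathcal T_C$ is convex and weak$^*$ compact in $L_\infty$. If it did not meet $\{m:m\ge1/2\}$, the two sets would be strictly separated by an element of $L_1$. This element has constant sign and so may be taken to be a probability density, contrary to what we have just proved. Thus some $m\ge1/2$ lies in $\mathcal M$, and $\gamma_p(I_X)=\gamma_p(m^{-1}m)\le2C$.
\end{proof}

\vspace{3mm}
\begin{center}
{\bf 4. Products of random linear polynomials}
\end{center}

In Sections 4--6 we fix $2<q<\infty$, and $c,C$ are positive constants depending only on $q$. Let $a_\sigma,b_\sigma$ be independent rotation invariant complex Gaussian variables, normalized by $\E|a_\sigma|^q=\E|b_\sigma|^q=1$. Let $\Gamma$ be the group of $N$th roots of unity with the uniform probability. For a function $f$ on $\Gamma$ we write $\|f\|_r$ for its norm in $L_r(\Gamma)$, and $\|f\|_{\cA}=\sum_{t=0}^{N-1}|\hat f(t)|$. Thus
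\begin{equation}\label{norms}
\|f\|_q\le\|f\|_\infty\le\|f\|_{\cA}\le\sqrt N\,\|f\|_q .
\end{equation}

\begin{lemma}\label{L2}
Let $s_1,\dots,s_{N-1}\in[0,1]$, $W=(1+\sum s_\sigma(1-s_\sigma))^{1/2}$ and
\begin{equation}\label{poly}
\varphi(\zeta)=\prod_{\sigma=1}^{N-1}\big(\sqrt{1-s_\sigma}\,a_\sigma+\sqrt{s_\sigma}\,b_\sigma\zeta\big).
\end{equation}
Then
$$
cW\le\E\|\varphi\|_\infty^q\le\E\|\varphi\|_{\cA}^q\le CW\qquad\mbox{and}\qquad\E\|\varphi\|_{q-1}^q\le CW^{-1/(q-1)} .
$$
\end{lemma}

\begin{proof}
The values of one factor at $\zeta,\zeta'\in\Gamma$ are jointly Gaussian. Their correlation coefficient $\rho$ satisfies $|\rho|^2=1-s_\sigma(1-s_\sigma)|\zeta-\zeta'|^2$. Put $\alpha=\E|a_\sigma|^{q/2}<1$. The Hermite expansion of $|\cdot|^{q/2}$ shows that the mean of the product of their moduli, raised to the power $q/2$, is at most $\alpha^2+|\rho|(1-\alpha^2)\le1-c(1-|\rho|^2)$. By independence,
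$$
\E|\varphi(\zeta)\varphi(\zeta')|^{q/2}\le\exp\big(-c(W^2-1)|\zeta-\zeta'|^2\big).
$$
Let $m$ be the least integer not smaller than $q$. With $\zeta_{m+1}=\zeta_1$, H\"older's inequality gives
$$
\E\|\varphi\|_{q/m}^q=\int_{\Gamma^m}\E\prod_{i=1}^m|\varphi(\zeta_i)|^{q/m}\le\int_{\Gamma^m}\prod_{i=1}^m\big(\E|\varphi(\zeta_i)\varphi(\zeta_{i+1})|^{q/2}\big)^{1/m}\le CW^{1-m}.
$$
Here we estimated the last factor by 1, and used that each of the other factors has integral at most $C(1/N+1/W)\le C/W$. Since $\E\|\varphi\|_q^q=1$, another application of H\"older's inequality yields
\begin{equation}\label{Lr}
\E\|\varphi\|_r^q\le CW^{1-q/r},\qquad1\le r\le q .
\end{equation}
For $r=q-1$ this is the last assertion. The lower estimate follows from
$$
1=\E\|\varphi\|_q^q\le\big(\E\|\varphi\|_\infty^q\big)^{1/q}\big(\E\|\varphi\|_{q-1}^q\big)^{1/q'} .
$$

For the norm $\|\varphi\|_{\cA}$ we argue as in the usual proof of Carlson's inequality. Put $\nu=\sum s_\sigma$ and $\tau=\pm1/W$. Then $e^{-\tau\nu}\varphi(e^\tau\zeta)=\kappa_\pm\varphi_\pm(\zeta)$, where $\varphi_\pm$ has the form (\ref{poly}) with the parameters $s'_\sigma=s_\sigma e^{2\tau}/(1-s_\sigma+s_\sigma e^{2\tau})$, and
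$$
\kappa_\pm^2=\prod_\sigma e^{-2\tau s_\sigma}(1-s_\sigma+s_\sigma e^{2\tau})\le\exp\Big(C\tau^2\sum_\sigma s_\sigma(1-s_\sigma)\Big)\le C .
$$
The degree of $\varphi$ is less than $N$, so the Cauchy--Schwarz inequality and Parseval's identity give
$$
\|\varphi\|_{\cA}\le\Big(\sum_te^{-2|t-\nu|/W}\Big)^{1/2}\Big(\sum_t|\hat\varphi(t)|^2e^{2|t-\nu|/W}\Big)^{1/2}\le C\sqrt W\,\big(\|\varphi_+\|_2+\|\varphi_-\|_2\big).
$$
As $s'_\sigma(1-s'_\sigma)\approx s_\sigma(1-s_\sigma)$, estimate (\ref{Lr}) with $r=2$ shows that $\E\|\varphi\|_{\cA}^q\le CW$.
\end{proof}

\begin{corollary}\label{C1}
Let $s_1,\dots,s_M\in[0,1]$, $M\ge N$, and $\beta=\frac1M\sum s_\sigma(1-s_\sigma)$. Form $\varphi$ from $N-1$ of these numbers, drawn at random without replacement. Then, the mean being taken also over this choice,
$$
\E\|\varphi\|_{\cA}^q\le C(1+N\beta)^{1/2},\qquad\E\|\varphi\|_{q-1}^q\le C(1+N\beta)^{-1/(2(q-1))}.
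$$
\end{corollary}

\begin{proof}
The variable $W^2-1$ has mean $(N-1)\beta$. Its summands lie in $[0,1]$ and have non-positive covariances, so its variance is at most $(N-1)\beta$. Hence $\E W^2\le1+N\beta$ and, by Chebyshev's inequality, $\E W^{-2}\le C/(1+N\beta)$. Now apply Lemma \ref{L2} and Jensen's inequality.
\end{proof}

\vspace{3mm}
\begin{center}
{\bf 5. A contraction which singles out product tensors}
\end{center}

We are going to construct a contraction $S$ of a Hilbert-valued $L_q$-space, whose almost fixed vectors are, in certain distinguished variables, close to multiples of the polynomials (\ref{poly}). The two estimates of Corollary \ref{C1} will then compensate each other, which is the content of Proposition \ref{P2}.

Let $H=H'\oplus H''$, where $H'=H''=\mathbb C^h$, and put $R_\zeta(v',v'')=(v',\zeta v'')$. All tensor products are Hilbertian, with the norm $|\cdot|$. Let $g$ be a unitarily invariant Gaussian complex-linear functional on $H$ such that $\E|g(v)|^q=|v|^q$. For $\xi\in H^{\otimes M}$ and $1\le\sigma\le M$, let $g_\sigma\xi$ be the result of applying $g$ to the $\sigma$th factor. Let $d_\sigma(\xi)$ be the distance from $\xi$ to the set of tensors $v\otimes\eta$ with $v$ in the $\sigma$th factor. We choose, in a Borel way, a unit vector $v=v_\sigma(\xi)$ for which this distance is attained.

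The following lemma is close in spirit to the product test of Harrow and Montanaro \cite{HM}. Its second assertion is false for $q=2$.

\begin{lemma}\label{L3}
We have $\E|g_\sigma\xi|^q\le|\xi|^q$. For every $\eps>0$ there is $C_\eps$, depending only on $\eps$ and $q$, such that
$$
d_\sigma(\xi)^q\le\eps|\xi|^q+C_\eps\big(|\xi|^q-\E|g_\sigma\xi|^q\big).
$$
\end{lemma}

\begin{proof}
Let $|\xi|=1$, and let $\lambda_1\ge\lambda_2\ge\dots$ be the squares of the Schmidt coefficients of $\xi$ with respect to the $\sigma$th factor. Then $\sum\lambda_i=1$, $d_\sigma(\xi)^2=1-\lambda_1$, and $|g_\sigma\xi|^2$ is distributed as $\sum\lambda_i|a_i|^2$. The first assertion follows from convexity. If $1-\lambda_1\ge\alpha:=\min(\eps^{2/q},1/2)$, then $(\lambda_i)$ is a convex combination of permutations of $(1-\alpha,\alpha,0,\dots)$. By the strict convexity of $t^{q/2}$,
$$
\E|g_\sigma\xi|^q\le\E\big((1-\alpha)|a_1|^2+\alpha|a_2|^2\big)^{q/2}<1 ,
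$$
and this proves the second assertion.
\end{proof}

For $A\subset\{1,\dots,M\}$ let $\xi_A=(\bigotimes_{\sigma\in A}v_\sigma)\otimes\eta_A$ be obtained from $\xi$ by projecting each factor $\sigma\in A$ orthogonally onto $\mathbb Cv_\sigma(\xi)$. By telescoping,
\begin{equation}\label{xiA}
|\xi-\xi_A|\le\sum_{\sigma\in A}d_\sigma(\xi),\qquad|\eta_A|\le|\xi| .
\end{equation}

\medskip
{\it The space $\cL$ and the operator $S$.} Fix an integer $L\ge1$. Constants which depend only on $q$ and $L$ are denoted by $C_L$. Let $\Gamma_j$ be the group of roots of unity of order $2^j$, and let $k=\sum_{j=0}^L(2^j-1)$. Everything that follows depends on an integer $n\ge2$, which is usually omitted from the notation. Put
$$
T=n^{L+1},\qquad M_t=k(2T-t),\qquad K_t=H^{\otimes M_t}\qquad(0\le t\le T).
$$
We take $h=h(n)$ so large that a standard Gaussian vector $\gamma$ in $\mathbb C^h$ satisfies
\begin{equation}\label{kappa}
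\kappa^{M_0}\le2,\qquad\mbox{where}\quad\kappa=(\E|\gamma|^q)^{1/q}/\,\E|\gamma| .
\end{equation}
This is possible because $\kappa\to1$ as $h\to\infty$.

For $1\le t\le T$ let $\Omega_t$ be the product probability space of the following independent objects:
\begin{itemize}
\item a uniformly distributed family $A_0,\dots,A_L$ of disjoint subsets of $\{1,\dots,M_{t-1}\}$ with $|A_j|=2^j-1$;
\item uniformly distributed points $\zeta_j\in\Gamma_j$, $0\le j\le L$;
\item copies $g^\sigma$ of $g$, $1\le\sigma\le M_{t-1}$.
\end{itemize}
The operator $D_t:K_{t-1}\to L_q(\Omega_t;K_t)$ applies the functional $g^\sigma R_{\zeta_j}$ to the $\sigma$th factor, for all $j$ and all $\sigma\in A_j$. The other factors are kept in their order. By Lemma \ref{L3}, $D_t$ is a contraction, even when the sets $A_j$ are fixed. Since $A_1$ is a uniformly distributed singleton, we also have
\begin{equation}\label{Dt}
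\|D_t\xi\|^q\le\frac1{M_{t-1}}\sum_\sigma\E|g_\sigma\xi|^q .
\end{equation}

Let $\Theta_t=\Omega_1\times\dots\times\Omega_t$ and
$$
\cL=\Big(\bigoplus_{t=1}^TL_q(\Theta_t;K_t)\Big)_{l_q}.
$$
Elements of $\cL$ are functions on the disjoint union of the $\Theta_t$, and $\int$ means the integral over this union. Define a contraction $S$ of $\cL$ by
$$
Sx=0\ \mbox{ on }\Theta_1,\qquad Sx(\theta,\omega)=\big(D_tx(\theta)\big)(\omega)\ \mbox{ for }\theta\in\Theta_{t-1},\ \omega\in\Omega_t,\ 2\le t\le T.
$$
Write ${\rm av}_\sigma$ for the arithmetic mean over the factors, and put $\delta(x)=(\int{\rm av}_\sigma\,d_\sigma(x)^q)^{1/q}$. By Lemma \ref{L3} and (\ref{Dt}),
\begin{equation}\label{delta}
\delta(x)^q\le\eps\|x\|^q+C_\eps\big(\|x\|^q-\|Sx\|^q\big).
\end{equation}

From now on, $\zeta_j$ denotes on $\Theta_t$ the variable which belongs to the {\it last} coordinate $\Omega_t$. Once $j$ is fixed, the norms $\|\cdot\|_r$ and $\|\cdot\|_{\cA}$ are taken in this variable only.

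For $\xi\ne0$ let $s_\sigma(\xi)=|P''_\sigma\xi|^2/|\xi|^2$, where $P''_\sigma$ projects the $\sigma$th factor onto $H''$. Put
$$
\beta(\xi)={\rm av}_\sigma\,s_\sigma(\xi)(1-s_\sigma(\xi)),\qquad w_j(\xi)=(1+2^j\beta(\xi))^{1/2},
$$
with $\beta(0)=0$. The functions $s_\sigma$ and $\beta$ do not change under multiplication by non-zero scalars, and they are 2-Lipschitz on the unit sphere. Comparing $\xi$ with $\xi_{\{\sigma\}}$, we get
\begin{equation}\label{ss}
\big|\,|v_\sigma(\xi)''|^2-s_\sigma(\xi)\big|\le4d_\sigma(\xi)/|\xi| .
\end{equation}

\begin{lemma}\label{L4}
Let $x\in\cL$, $i\ge1$ and $0\le j\le L$. There is an element $\varphi\eta\in\cL$, where $\varphi$ is scalar-valued and $\eta$ does not depend on $\zeta_j$, such that
\begin{eqnarray}
\|S^ix-\varphi\eta\|&\le&2^j\delta(x),\label{appr}\\
\int\|\varphi\|_{\cA}^q\,|\eta|^q&\le&C\int w_j(x)|x|^q+C_L\,\delta(x)\|x\|^{q-1},\label{up}\\
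\int\|\varphi\|_{q-1}^q\,|\eta|^q&\le&C\int w_j(x)^{-1/(q-1)}|x|^q+C_L\,\delta(x)\|x\|^{q-1}.\label{down}
\end{eqnarray}
\end{lemma}

\begin{proof}
On $\Theta_t$ with $t\le i$ we have $S^ix=0$, and we put $\varphi=1$, $\eta=0$. At any other point $(\theta,\omega_1,\dots,\omega_i)$ the value of $S^ix$ is obtained by applying functionals to some of the factors of $\xi=x(\theta)$. Let $A$ consist of those factors of $\xi$ which form the set $A_j$ in the last step $\omega_i$. For fixed $\theta$ it is a uniformly distributed set of $2^j-1$ factors.

Apply the same functionals to $\xi_A$ instead of $\xi$. By (\ref{xiA}), the resulting function differs from $S^ix$ by at most $2^j\delta(x)$ in norm. It has the form $\varphi\eta$, where
$$
\varphi=\prod_{\sigma\in A}g^\sigma\big(R_{\zeta_j}v_\sigma(\xi)\big),
$$
$g^\sigma$ being the copy of $g$ which acts on the factor $\sigma$, and $\eta$ is obtained by applying the remaining functionals to $\eta_A$.

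Fix $\theta$ and all the sets occurring in $\omega_1,\dots,\omega_i$. Then $\varphi$ is distributed as (\ref{poly}) with the parameters $|v_\sigma(\xi)''|^2$, $\sigma\in A$. The vector $\eta$ is independent of this polynomial, and $\E|\eta|^q\le|\xi|^q$. Now average over $A$ by means of Corollary \ref{C1}. By (\ref{ss}), the number $\beta$ of that corollary differs from $\beta(\xi)$ by at most $4\,{\rm av}_\sigma\,d_\sigma(\xi)/|\xi|$. Replacing it by $\beta(\xi)$ therefore costs at most $C_L|\xi|^{q-1}{\rm av}_\sigma\,d_\sigma(\xi)$. Integration in $\theta$ and H\"older's inequality give (\ref{up}) and (\ref{down}).
\end{proof}

\begin{remark}\label{R1}
{\rm Lemma \ref{L3} and estimates (\ref{delta}), (\ref{appr}) hold, with the same proofs and constants, for functions with values in $K_t\otimes\mathbb C^d$. No functional is applied to the additional factor.}
\end{remark}

\begin{lemma}\label{L5}
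Let $0\le j\le L$ and $\Phi(\xi)=w_j(\xi)^{1/(q-1)}\xi$. Applied pointwise, $\Phi$ is a $C_L$-Lipschitz map of $\cL$, and
$$
\|S\Phi(x)-\Phi(Sx)\|\le C_L\big(\delta(x)+\|x\|/T\big).
$$
\end{lemma}

\begin{proof}
The function $w_j^{1/(q-1)}$ is homogeneous of degree zero, and it is bounded and Lipschitz on the unit sphere with constants $C_L$. This gives the first assertion.

Let $\xi\in K_{t-1}$, fix the sets $A_0,\dots,A_L$, and let $A$ be their union. Every value of $D_t\xi_A$ is a scalar multiple of $\eta_A$. The numbers $s_\sigma$, $\sigma\notin A$, are the same for $\xi_A$ and $\eta_A$, so $|\beta(\xi_A)-\beta(\eta_A)|\le k/M_{t-1}\le1/T$. Hence, the norms being taken with the sets fixed,
$$
\|D_t\Phi(\xi_A)-\Phi(D_t\xi_A)\|\le C_L|\xi|/T .
$$
Replacing $\xi_A$ by $\xi$ changes the left-hand side by at most $C_L|\xi-\xi_A|$. It remains to use (\ref{xiA}) and integrate.
\end{proof}

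\medskip
{\it The spaces $E_j$.} Fix $r\in\{1,\infty\}$. Let $Z_j$ be the space of complex functions on $\Gamma_j$ with the norm $\|\cdot\|_{\cA}$ if $r=1$, and $\|\cdot\|_\infty$ if $r=\infty$. It is isometric to the complex space $l_r^{2^j}$. Separating the variable $\zeta_j$, write $\Theta_t=\Theta_t^j\times\Gamma_j$, and put
$$
E_j=\Big(\bigoplus_{t=1}^TL_q\big(\Theta_t^j\times\{-1,1\}^{\dim K_t};Z_j\big)\Big)_{l_q}.
$$
Note that $E_0$ is a complex $L_q$-space. Let $(e_\alpha)$ be an orthonormal basis of $K_t$ and $(r_\alpha)$ the Rademacher functions on $\{-1,1\}^{\dim K_t}$. Define $J_j:\cL\to E_j$ and $Q_j:E_j\to\cL$ on the $t$th summands by
$$
J_jx=\sum_\alpha r_\alpha\,(x,e_\alpha),\qquad Q_jf=\sum_\alpha\E_{(r_\alpha)}(r_\alpha f)\,e_\alpha .
$$
By (\ref{norms}) and the inequalities of Bessel and Khintchine,
\begin{equation}\label{JQ}
Q_jJ_j=I,\qquad\|Q_j\|\le1,\qquad\|J_j\|\le C2^{j/2}.
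\end{equation}

Now keep $L$ fixed and let $n\to\infty$ along a free ultrafilter $\cU$. All limits in $n$ are taken along $\cU$, and ultraproducts of operators are denoted by the same letters as the operators. The ultraproduct $\cL_\cU$ is isometric to a subspace of an $L_q$-space, so it is reflexive and smooth. Put
$$
F=\{x\in\cL_\cU:Sx=x\}.
$$
By the mean ergodic theorem, the operators $\frac1m\sum_{i=1}^mS^i$ converge strongly on $\cL_\cU$ to a projection $P$ onto $F$. By (\ref{delta}),
\begin{equation}\label{pure}
\lim\delta(x_n)=0\qquad\mbox{for every }x=(x_n)\in F .
\end{equation}
We call an operator $\Pi$ on $\cL_\cU$ an {\it averaging operator} if it is an ultraproduct of convex combinations of the powers $S^i$, $i\ge1$, and satisfies $\Pi S=\Pi$. The combinations may depend on $n$. Such an operator takes values in $F$, and $\Pi P=\Pi$.

\begin{proposition}\label{P2}
(i) If $\Pi$ is an averaging operator and $|l-j|\le2$, then $\|J_l\Pi Q_j\|\le C$, where $C$ does not depend on $L$.

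(ii) Every finite-dimensional subspace of $J_j(F)$ is isometric to a subspace of an $L_q$-space.
\end{proposition}

\begin{proof}
(i) Take $f=(f_n)\in(E_j)_\cU$ with $\|f\|\le1$. Let $x=(x_n)=PQ_jf$, and put
$$
a=\lim\Big(\int w_j(x_n)|x_n|^q\Big)^{1/q}.
$$
If $\eta$ does not depend on $\zeta_l$, Khintchine's inequality gives
\begin{equation}\label{Jphi}
\|J_l(\varphi\eta)\|^q\approx\int\|\varphi\|_{Z_l}^q|\eta|^q .
\end{equation}
We use (\ref{appr}) and (\ref{up}) with the index $l$. These estimates are uniform in $i$, and their error terms vanish in the limit by (\ref{pure}). Since $w_l\le2w_j$, we obtain
$$
\|J_l\Pi Q_jf\|=\|J_l\Pi x\|\le Ca .
$$
It remains to show that $a\le C$.

Let $y=(\Phi(x_n))$. By Lemma \ref{L5} and (\ref{pure}), $y\in F$. By smoothness, there is exactly one functional $y^*$ on $\cL_\cU$ with $\|y^*\|\le\|y\|^{q-1}$ and $y^*(y)=\|y\|^q$. For {\it any} sequence $(y_n)$ representing $y$ it is given by
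\begin{equation}\label{dual}
y^*(z)=\lim{\rm Re}\int|y_n|^{q-2}(z_n,y_n).
\end{equation}
The functional $y^*\circ S$ has the same two properties. Hence $y^*\circ S=y^*$, and so $y^*\circ P=y^*$. Taking $y_n=\Phi(x_n)$ in (\ref{dual}), we find
$$
a^q=y^*(x)=y^*(Q_jf).
$$
Now apply Lemma \ref{L4} to $\Phi(x_n)$ with $i=1$. Since $y\in F$, the resulting sequence $(\varphi_n\eta_n)$ also represents $y$. Inserting it in (\ref{dual}), we get
\begin{eqnarray*}
a^q&\le&\lim\int\E_{(r_\alpha)}\Big[\|f_n\|_\infty\,\Big|\sum_\alpha r_\alpha(e_\alpha,\eta_n)\Big|\Big]\,\|\varphi_n\|_{q-1}^{q-1}\,|\eta_n|^{q-2}\\
&\le&\|f\|\,\lim\Big(\int\|\varphi_n\|_{q-1}^q\,|\eta_n|^q\Big)^{1/q'},
\end{eqnarray*}
where we used H\"older's inequality, (\ref{norms}) and $q'<2$. Finally, $w_j(\Phi(\xi))=w_j(\xi)$, and therefore
$$
w_j(\Phi(\xi))^{-1/(q-1)}|\Phi(\xi)|^q=w_j(\xi)|\xi|^q .
$$
Thus (\ref{down}) gives $a^q\le Ca^{q-1}$, that is, $a\le C$.

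(ii) Let $x^1,\dots,x^d\in F$. The function $\sum_\nu x_n^\nu\otimes e_\nu$, with values in $K_t\otimes\mathbb C^d$, is in the limit fixed by $S\otimes I$. By Remark \ref{R1}, the $x^\nu$ have representatives $(\varphi_n\eta_n^\nu)$ with a {\it common} scalar factor $\varphi_n$ and with $\eta_n^\nu$ not depending on $\zeta_j$. For all real $\lambda_\nu$,
$$
\Big\|J_j\sum_\nu\lambda_\nu\varphi_n\eta_n^\nu\Big\|^q=\int\|\varphi_n\|_{Z_j}^q\,\E_{(r_\alpha)}\Big|\sum_\nu\lambda_\nu\sum_\alpha r_\alpha(\eta_n^\nu,e_\alpha)\Big|^q .
$$
So for each $n$ the span of the vectors $J_j(\varphi_n\eta^\nu_n)$ imbeds isometrically into an $L_q$-space. This property passes to the ultraproduct.
\end{proof}

\vspace{3mm}
\begin{center}
{\bf 6. Finite-dimensional complemented subspaces of $l_q(l_1)$ and $l_q(l_\infty)$}
\end{center}

\begin{theorem}\label{T3}
Let $2<q<\infty$ and $r\in\{1,\infty\}$. There is a constant $C_q$ such that, for all $d\in\mathbb N$, $\eps>0$ and $\Lambda>1$, some finite-dimensional space $X$ has the following properties:
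\begin{itemize}
\item[$(i)$] the identity of $X$ $C_q$-factors through $l_q^m(l_r^N)$ for some $m$ and $N$;
\item[$(ii)$] $c_q(Y)\le1+\eps$ for every subspace $Y\subset X$ with $\dim Y\le d$;
\item[$(iii)$] $c_q(X)\ge\Lambda$.
\end{itemize}
\end{theorem}

\begin{proof}
We keep the notation of Section 5 and choose $L$ later. The space will be a renorming of $\cL$, modelled on the discrete description of real interpolation spaces, with the dyadic decomposition replaced by differences of Ces\`aro means of $S$. Put
$$
\Pi_j=\frac1{n^j}\sum_{i=1}^{n^j}S^i\quad(1\le j\le L),\qquad\Pi_j=I\quad(j\le0),\qquad\Pi_j=0\quad(j>L),
$$
and
$$
\Delta_j=\Pi_j-\Pi_{j+1},\qquad\widetilde\Delta_j=\Pi_{j-1}-\Pi_{j+2}\qquad(0\le j\le L).
$$
Then $\sum\Delta_j=I$. For $1\le j\le L$ we have $\|S^i\Pi_j-\Pi_j\|\le2i/n^j$. Hence in the ultraproduct $\Pi_1,\dots,\Pi_L$ are averaging operators, and $\Pi_l\Pi_j=\Pi_j$ whenever $l<j$. Consequently, on $\cL_\cU$,
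\begin{equation}\label{DD}
\widetilde\Delta_j\Delta_j=\Delta_j,\qquad\Delta_l\widetilde\Delta_j=0\quad\mbox{if }|l-j|>2 .
\end{equation}
Let $X_n$ be the space $\cL$ with the norm
\begin{equation}\label{Xnorm}
\|x\|_{X_n}=\Big(\sum_{j=0}^L\|J_j\Delta_jx\|_{E_j}^q\Big)^{1/q}.
\end{equation}
By (\ref{JQ}), it is $C_L$-equivalent to the original norm. We first verify the three properties for $X_n$, and then make the space finite-dimensional.

\medskip
{\it Factorization.} Let $E=(\bigoplus_{j=0}^LE_j)_{l_q}$. Define an isometry $U:X_n\to E$ and an operator $V:E\to X_n$ by
$$
Ux=(J_j\Delta_jx)_j,\qquad V(f_j)_j=\sum_j\widetilde\Delta_jQ_jf_j .
$$
By (\ref{JQ}) and (\ref{DD}), $\lim\|VU-I\|=0$. Further, $\|V\|=\|UV\|$, and $UV$ is the matrix with the entries $J_l\Delta_l\widetilde\Delta_jQ_j$. In the ultraproduct they vanish for $|l-j|>2$.

Let $|l-j|\le2$. If $l\ge1$, then $\Delta_l\widetilde\Delta_j$ is a signed sum of four products, each of which is zero or an averaging operator. The entry then has norm at most $C$, by Proposition \ref{P2}(i). If $l=0$, the same follows directly from (\ref{JQ}). The matrix has only five non-zero diagonals, so $\lim\|V\|\le C$. Thus, for $\cU$-almost all $n$, the identity $(VU)^{-1}VU$ of $X_n$ $C$-factors through $E$, with $C$ independent of $L$.

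\medskip
{\it Subspaces of small dimension.} For $j\ge1$ the operator $\Delta_j$ maps $\cL_\cU$ into $F$. Hence $(X_n)_\cU$ is isometric to a subspace of
$$
\big((E_0)_\cU\oplus J_1(F)\oplus\dots\oplus J_L(F)\big)_{l_q}.
$$
By Proposition \ref{P2}(ii), $c_q(Y)=1$ for all its finite-dimensional subspaces $Y$. If $Y_n\subset X_n$ and $\dim Y_n\le d$, then the Banach--Mazur distance from $Y_n$ to $(Y_n)_\cU$ tends to 1, so $\lim c_q(Y_n)=1$. Therefore, for $\cU$-almost all $n$, the space $X_n$ satisfies (ii) with $\eps/2$ in place of $\eps$.

\medskip
{\it Distance from subspaces of $L_q$.} Define a contraction $B:K_0\to\cL$ by
$$
B\xi=T^{-1/q}\,(D_t\cdots D_1\xi)_{t=1}^T ,
$$
where each $D_t$ is applied pointwise. The function $S^iB\xi$ vanishes on $\Theta_1,\dots,\Theta_i$ and equals $B\xi$ elsewhere. Since $T=n^{L+1}$, it follows that $\|\Pi_jB-B\|\le n^{-1/q}$ for $j\le L$, and hence
$$
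\big|\,\|B\xi\|_{X_n}-\|J_LB\xi\|\,\big|\le C_Ln^{-1/q}|\xi| .
$$
Let $\xi=v_1\otimes\dots\otimes v_{M_0}$ with unit vectors $v_\sigma$. On each $\Theta_t$, once all the sets are fixed, $B\xi=T^{-1/q}\varphi(\zeta_L)\eta$. Here $\varphi$ is a polynomial (\ref{poly}) whose $2^L-1$ parameters are among the numbers $|v_\sigma''|^2$, while $\eta$ is independent of it and $\E|\eta|^q=1$. By (\ref{Jphi}) and Lemma \ref{L2}, for large $n$,
\begin{equation}\label{two}
\begin{array}{ll}
\|B\xi\|_{X_n}\le C&\mbox{if all }|v''_\sigma|^2\in\{0,1\},\\[1mm]
\|B\xi\|_{X_n}\ge c\,2^{L/(2q)}&\mbox{if all }|v''_\sigma|^2=1/2 .
\end{array}
\end{equation}

We show that this cannot happen in $L_q$. Let $\gamma',\gamma''$ be independent standard Gaussian vectors in $H',H''$, and let $u'=\gamma'/|\gamma'|$, $u''=\gamma''/|\gamma''|$. Put $y=(u',u'')/\sqrt2$, and let $z$ be $(u',0)$ or $(0,u'')$ according to an independent fair coin. Let $\psi$ be a real-linear functional on $H$. By Jensen's inequality conditionally on $u',u''$, and then by the convexity of $t^{q/2}$ applied to the variances,
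\begin{eqnarray*}
(\E|\gamma'|)^q\;\E|\psi(y)|^q&\le&\E\big|\psi(\gamma',\gamma'')/\sqrt2\big|^q\\
&\le&\frac12\big(\E|\psi(\gamma',0)|^q+\E|\psi(0,\gamma'')|^q\big)\;=\;\E|\gamma'|^q\;\E|\psi(z)|^q .
\end{eqnarray*}
That is, $\E|\psi(y)|^q\le\kappa^q\,\E|\psi(z)|^q$.

Let ${\bf y}$ and ${\bf z}$ be the tensor products of $M_0$ independent copies of $y$ and of $z$, respectively. Replacing one factor at a time and using (\ref{kappa}), we get $\E|\psi({\bf y})|^q\le2^q\,\E|\psi({\bf z})|^q$ for every real-linear functional $\psi$ on $K_0$. After integration, this gives
$$
\E\|R{\bf y}\|^q\le2^q\,\E\|R{\bf z}\|^q
$$
for every real-linear map $R:K_0\to L_q(\mu)$. Together with (\ref{two}), it shows that the finite-dimensional subspace $B(K_0)$ of $X_n$ satisfies $c_q(B(K_0))\ge c\,2^{L/(2q)}$. We choose $L$ so that this number exceeds $2\Lambda$, and then fix one $n$ for which all three conclusions hold.

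\medskip
{\it Passage to finite dimension.} Let $(\mathcal F_\nu)$ be an increasing sequence of finite algebras which generates the Borel sets of the space of functionals on $H$. Then $\E(g|\mathcal F_\nu)\to g$ in $L_q$. Replace every copy of $g$ in the definition of $S$ by the corresponding copy of $\E(g|\mathcal F_\nu)$. The resulting operators $S_\nu$ on $\cL$ converge to $S$ in norm. So the norms (\ref{Xnorm}) built from $S_\nu$ converge to $\|\cdot\|_{X_n}$ uniformly on bounded sets, and the corresponding operators $U_\nu,V_\nu$ converge to $U,V$ in norm.

Let $\cL^\nu\subset\cL$ and $E^\nu\subset E$ consist of the functions which are $\mathcal F_\nu$-measurable in each Gaussian variable. These spaces are finite-dimensional, $S_\nu$ leaves $\cL^\nu$ invariant, and $U_\nu,V_\nu$ act between $\cL^\nu$ and $E^\nu$. Let $X$ be $\cL^\nu$ with the norm built from $S_\nu$, for a large $\nu$. Then (ii) holds. The union of the $\cL^\nu$ is dense in $\cL$, so $X$ contains an almost isometric copy of $B(K_0)$, and (iii) holds as well. The identity of $X$ $C$-factors through $E^\nu$, which is a finite $l_q$-sum of spaces $Z_j$. Each $Z_j$ is $\sqrt2$-isomorphic to the real space $l_r^{2^{j+1}}$, and (i) follows.
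\end{proof}

\vspace{3mm}
\begin{center}
{\bf 7. $ces_p$, $p\ne2$, has a continuum of complemented subspaces which are not Banach lattices}
\end{center}

It remains to add up spaces of rapidly growing dimensions, which is a standard device.

\begin{theorem}\label{T4}
Let $1<p<\infty$ and $p\ne2$. Each of the spaces $ces_p$ and $Ces_p(I)$ has a continuum of pairwise non-isomorphic superreflexive complemented subspaces, none of which is isomorphic to a Banach lattice or to a complemented subspace of a space $L_p(\mu)$.
\end{theorem}

\begin{proof}
Let $q=\max(p,p')$. Put $r=1$ if $p>2$, and $r=\infty$ if $p<2$. Fix $\eps>0$ with $(1+\eps)^q<2$. Choose inductively spaces $X_1,X_2,\dots$ by Theorem \ref{T3}, with the parameters
$$
d_i=2+\sum_{l<i}\dim X_l,\qquad\Lambda_i=i\,d_i .
$$
For an infinite set $A\subset\mathbb N$ let $Y_A=(\bigoplus_{i\in A}X_i)_{l_q}$. Put $W_A=Y_A$ if $p>2$, and $W_A=Y_A^*$ if $p<2$. By property (i), the identity of $W_A$ factors through an $l_p$-sum of finite-dimensional $l_1$-spaces. By Proposition \ref{P1}, $W_A$ is isomorphic to a complemented subspace of $ces_p$ and of $Ces_p(I)$.

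By property (ii) and Clarkson's inequality,
$$
\|x+y\|^q+\|x-y\|^q\le(1+\eps)^q\,2^{q-1}\big(\|x\|^q+\|y\|^q\big)
$$
in every $X_i$, and hence in $Y_A$. So $Y_A$ is uniformly non-square. By the theorem of James \cite{Ja} it is superreflexive, and the same is true of its dual.

By property (iii), $Y_A$ does not imbed into an $L_q$-space. Hence $W_A$ is not isomorphic to a complemented subspace of an $L_p$-space. By Theorem \ref{T2}, it is not isomorphic to a Banach lattice.

Finally, let $i\notin A$, and let $Y$ be a subspace of $Y_A$ with $\dim Y=\dim X_i$. Denote by $Y^l$ the projection of $Y$ into $X_l$. For $l<i$, John's theorem gives $c_q(Y^l)\le(\dim X_l)^{1/2}\le d_i$. For $l>i$ we have $\dim Y^l\le d_l$, so $c_q(Y^l)\le1+\eps\le d_i$. Since $Y\subset(\bigoplus Y^l)_{l_q}$, we get $c_q(Y)\le d_i$. Therefore every imbedding of $X_i$ into $Y_A$ has distortion at least $i$, and $Y_{A'}$ does not imbed into $Y_A$ when $A'\setminus A$ is infinite. A continuum of infinite subsets of $\mathbb N$ with finite pairwise intersections now gives the required family.
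\end{proof}

Theorems \ref{T1} and \ref{T4}, together with Proposition \ref{P1} and duality, give the following characterization.

\begin{corollary}\label{C2}
Let $1<p<\infty$, and let $X$ be one of the spaces $ces_p$, $(\bigoplus l_1^n)_{l_p}$ and $(\bigoplus l_\infty^n)_{l_p}$. The following conditions are equivalent:
\begin{itemize}
\item[$(i)$] $p=2$;
\item[$(ii)$] every infinite-dimensional complemented subspace of $X$ is isomorphic to $l_p$ or to $X$;
\item[$(iii)$] $X$ has fewer than continuum many isomorphic types of complemented subspaces;
\item[$(iv)$] every complemented subspace of $X$ has an unconditional basis;
\item[$(v)$] every complemented subspace of $X$ is isomorphic to a Banach lattice.
\end{itemize}
\end{corollary}

\begin{remark}\label{R2}
{\rm Reflexivity cannot be omitted in the part of Theorem \ref{T1} concerning $Ces_2(I)$. This space contains complemented copies of all complemented subspaces of $L_1[0,1]$, and we do not classify those.}
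\end{remark}

\end{document}
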